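\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Pf}{\mathbb P}
\newcommand{\Ef}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\pp}{\mathsf p}
\newcommand{\rr}{\mathsf r}
\newcommand{\Dt}{\mathsf D}
\newcommand{\occ}{\operatorname{occ}}
\newcommand{\Zi}{Z^{\mathrm{irr}}}
\title{\textbf{Local limits of uniform graphs on surfaces of high genus}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Consider a uniform simple graph on $n$ labelled vertices, conditioned to be embeddable in a surface whose genus is proportional to $n$. No embedding is part of the data. We prove that this graph converges locally to a one-ended infinite planar graph, which we construct, and that deviations from the limit are exponentially unlikely. The surface may be orientable or not, and the number of edges may be free or prescribed.

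We also give an explicit formula for the number of such graphs up to a factor $e^{o(n)}$, where the known estimates lose a factor $e^{O(n)}$. The proof goes through an exponential concentration theorem for high genus maps on arbitrary surfaces.
\end{abstract}

\section{Introduction}

\paragraph{Enumeration of graphs on surfaces.}
Let $S$ be a closed connected surface, of Euler genus $h=2-\chi(S)$. We write $\cG(n,S)$ for the set of simple graphs on $\{1,\dots,n\}$ that can be embedded in $S$, and $\cG(n,m,S)$ for those with $m$ edges. Gim\'enez and Noy \cite{GN}, building on \cite{BGW}, counted these sets asymptotically for the sphere. Every fixed surface was then treated in \cite{CFGMN,BG}. Surfaces depending on $n$ are studied in \cite{DKMS,MS1,MS2}. For $h$ of order $n$, the best estimate we know of is $|\cG(n,S)|=n!\,h!\,e^{O(n)}$, due to McDiarmid and Saller \cite{MS1}.

\paragraph{Random graphs on surfaces.}
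Stufler \cite{Stu} proved that uniform planar graphs have a local limit, and the sparse planar case is treated in \cite{KM}. When $h$ is proportional to $n$, to our knowledge no local limit was known for a uniform element of $\cG(n,S)$, nor even a law of large numbers for its number of edges.

In fixed genus, one passes from maps to graphs by showing that a typical $3$-connected map has large face-width, which makes its embedding unique. This route is not available in high genus, where short non-contractible cycles do not disappear \cite{Louf}.

\paragraph{Random maps in large genus.}
Much more is known when the embedding is given. Budzinski and Louf \cite{BL1} showed that the hyperbolic triangulations of Curien \cite{Cur} are the local limits of high genus triangulations. Their theorem has been extended to bipartite maps \cite{BL2,Bud2} and, by Lions, to triangulations with boundaries \cite{Lio}; see \cite{Lio2} for typical distances. All these works concern orientable surfaces.

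Our starting point is the proof of local planarity in \cite{Lio}. It removes linearly many copies of a pattern at once, so it tolerates errors of size $e^{O(n)}$, and Lions suggested that it should apply to other models. We use it on the way to graphs, for which we have neither a peeling process nor a recurrence on the genus.

\paragraph{The infinite maps and graphs.}
Fix $u>0$. Let $p,q$ be the power series in $t$, without constant term, defined by
\begin{equation}\label{eq:pq}
p=ut+p^2+2pq,\qquad q=t+q^2+2pq,
\end{equation}
and let $t_c(u)$ be their radius of convergence. For $0<t<t_c(u)$, set $\Delta=(1-2p-2q)^2-4pq$ and
\begin{gather}
A(u,t)=\frac{\sqrt\Delta}{2t}-u\log\frac{1-2q+\sqrt\Delta}{1-2q-\sqrt\Delta}-\log\frac{1-2p+\sqrt\Delta}{1-2p-\sqrt\Delta},\label{eq:A}\\
L(u,t)=\frac{pq(1-2p-2q)}{ut^2},\qquad N(u,t)=\frac{L-1-(1+u)tL^2}{utL^2}.\label{eq:N}
\end{gather}
To $(u,t)$ we associate a random infinite map of the plane $\mathbb M_{u,t}$. View it as a gluing of squares, one for each edge. Its law is characterized by
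\begin{equation}\label{eq:markov}
\Pf(\pp\subset\mathbb M_{u,t})=C_\ell\,u^{v}t^{k}
\end{equation}
for every disc $\pp$ of perimeter $2\ell$ made of $k$ squares and having $v$ vertices of the map in its interior. The numbers $C_\ell$ are given by \eqref{eq:C}. This map has a unique infinite $3$-connected core $\mathbb I_{u,t}$.

The limit graph is built on this core. A \emph{vertex gadget} is a connected simple planar graph with a marked vertex. A \emph{network} is a connected simple graph with two ordered poles, such that adding an edge between the poles gives a planar multigraph without cut vertex. An \emph{edge gadget} is a network with a vertex gadget attached at each vertex other than the poles. A gadget with $n$ labelled vertices and $m$ edges has weight $x^ny^m/n!$, the poles being unlabelled. Let $X=X(x,y)$ and $Y=Y(x,y)$ be the total weights of vertex gadgets and of edge gadgets. Both series are determined in \cite{BGW,GN}.

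Let $\mathcal D$ be the set of $(x,y)\in(0,\infty)^2$ such that $X$ and $Y$ converge near $(x,y)$, and $Y=N(X,t)$ for some $t<t_c(X)$. This $t$ is unique, and we put
\[
\Lambda(x,y)=A(X,t).
\]
The graph $\mathbb G_{x,y}$ is obtained from $\mathbb I_{X,t}$ by replacing its vertices and edges by independent gadgets, sampled proportionally to their weights, and rooting at a typical vertex as in \eqref{eq:defG}. It is planar, one-ended and locally finite.

\paragraph{Uniform graphs in high genus.}
Let $(S_n)$ be surfaces, orientable or not, whose Euler genera satisfy $h_n/n\to\theta\in(0,\infty)$. We consider two models.
\begin{itemize}
\item[(F)] \emph{Free number of edges.} Here $\cG_n=\cG(n,S_n)$. We take $y=1$, and $x$ minimizes $x^{-1}\Lambda(x,1)^{-\theta}$.
\item[(P)] \emph{Prescribed number of edges.} Here $\cG_n=\cG(n,m_n,S_n)$, where $m_n/n\to\mu$ and $1+\theta<\mu<3+3\theta$. The pair $(x,y)$ minimizes $x^{-1}y^{-\mu}\Lambda(x,y)^{-\theta}$.
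\end{itemize}
In both cases the minimizer exists in $\mathcal D$ and is unique (Lemma~\ref{lem:param}). The range of $\mu$ is the natural one: by Euler's formula, every connected graph with $m<n+h$ embeds in $S$, and no graph with $m>3n+3h-6$ does.

\begin{theorem}\label{thm:local}
In models \textup{(F)} and \textup{(P)}, a uniform element $G_n$ of $\cG_n$ converges locally to $\mathbb G_{x,y}$. More precisely, for every $r\ge0$, every rooted graph $H$ and every $\varepsilon>0$, there is $c>0$ such that, for $n$ large,
\[
\Pf\Big(\Big|\tfrac1n\#\{z:B_r(G_n,z)\simeq H\}-\Pf\big(B_r(\mathbb G_{x,y})\simeq H\big)\Big|>\varepsilon\Big)\le e^{-cn}.
\]
In model \textup{(F)}, the number of edges divided by $n$ converges to $-\theta\,\partial_y\log\Lambda(x,1)$, also with exponentially unlikely deviations.
\end{theorem}

Orientability does not affect the limit, but it does affect the count. Put $\varkappa(S)=1$ if $S$ is orientable and $\varkappa(S)=2$ otherwise.

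\begin{theorem}\label{thm:count}
In models \textup{(F)} and \textup{(P)}, with the factor $y^{-m_n}$ omitted in \textup{(F)},
\[
|\cG_n|=n!\;h_n!\;x^{-n}\,y^{-m_n}\Big(\frac{\varkappa(S_n)}{\Lambda(x,y)}\Big)^{h_n}e^{o(n)}.
\]
\end{theorem}

Both theorems also hold for connected graphs. We do not treat $\theta=0$ or the endpoints of the range of $\mu$.

The proofs rest on a result about maps. Give a map $M$ with $V$ vertices and $E$ edges the weight $w(M)=u^Vt^E$. Let $M_S$ be a random map on $S$, chosen with probability proportional to $w(M)/|\mathrm{Aut}(M)|$.

\begin{theorem}\label{thm:maps}
Let $u>0$ and $0<t<t_c(u)$. As $h\to\infty$, whether $S$ is orientable or not, the empirical local law of $M_S$ converges exponentially fast to the law of $\mathbb M_{u,t}$.
\end{theorem}

The terminology is defined in Section~\ref{sec:loc}. For $u=1$, orientable surfaces and fixed size, the convergence without a rate is the case of quadrangulations in \cite{BL2}.

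\paragraph{Strategy of the proof.}
Maps and graphs can be built from the same $3$-connected cores. This is the classical route to enumeration \cite{BGW,CFGMN,BG}, and Stufler \cite{Stu} used it to transfer local limits in the planar case. In high genus our comparison of the two models loses a factor $e^{o(n)}$. Convergence in probability would not survive this loss, which is why we need the exponential rate in Theorem~\ref{thm:maps}.

Section~\ref{sec:est} computes the partition function of orientable maps from the Carrell--Chapuy recurrence. Section~\ref{sec:maps} proves Theorem~\ref{thm:maps}. There, a switching argument in the spirit of \cite{Cha} shows that the spatial Markov property holds inside a single sample, except with exponentially small probability. An extension of the argument of \cite{Lio} then gives planarity and one-endedness. Since the limit does not depend on orientability, the non-orientable partition function follows by integration.

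Section~\ref{sec:graphs} passes to graphs. The main step is to show that a graph has at most $e^{o(n)}$ typical descriptions as a core with gadgets. Two such descriptions have a joint local limit, in which they must agree by Whitney's theorem. They therefore differ in $o(n)$ places.

\section{Preliminaries}

The letters $K$ and $c$ denote positive constants. They may depend on the fixed parameters and change from line to line.

\subsection{Definitions}

We use squares whose corners are alternately black and white. A \emph{gluing} is a finite or countable family of squares, with a partial matching of their sides that connects the family. Matched sides are identified so that colours agree. Sides of squares are called \emph{flags}, and a gluing is \emph{rooted} by distinguishing a flag. Unmatched sides are \emph{free}. In a finite gluing they form disjoint cycles of even length, called \emph{holes}.

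A \emph{map} is a gluing without free sides. Its vertices are the black vertices, its edges are the black diagonals, and its faces are the white vertices. For finite maps, this is the usual notion of a cellular embedding of a multigraph. A \emph{plane map} is an infinite map with finite vertex and face degrees whose surface is the plane. A map with $E$ edges has $4E$ flags, so the normalizing constant for $M_S$ is
\[
Z_S(u,t)=\sum_{M\text{ rooted on }S}\frac{w(M)}{4E(M)}.
\]
By Euler's formula, every map on $S$ has $E\ge h$.

A \emph{piece} is a finite rooted gluing with at least one hole. We call it a \emph{patch}, a \emph{ring} or a \emph{band} if its surface is respectively a disc, an annulus or a M\"obius band. A piece $\pp$ with $k$ squares and $v$ black vertices off its boundary has weight $w(\pp)=u^vt^k$. We write $\pp\subset(M,f)$ if the squares of $\pp$ inject into those of $M$, with matched sides going to matched sides and the root going to the flag $f$. Free sides of $\pp$ may be matched with each other in $M$. The number of such flags $f$ is $\occ_\pp(M)$. Copies of pieces are \emph{disjoint} if they share no square.

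A \emph{filling} of a hole is a way of gluing its sides to each other and to finitely many new squares that closes the hole by a disc. Its weight is $t$ for each new square and $u$ for each black vertex that is new or lies on the hole.

\subsection{Combinatorics}

Let $Q_g(t)=\sum_kQ^k_gt^k$ be the total weight of rooted orientable maps with $g$ handles, the edgeless map having weight $u$. Put $\Dt=t\,\partial_t$ and $U_g=(2\Dt+1)Q_g$. The recurrence of Carrell and Chapuy \cite[Theorem 2]{CC}, after exchanging vertices and faces, reads
\begin{equation}\label{eq:CC}
U_g+Q_g=2u\mathbf 1_{g=0}+4(1+u)t\,U_g+t^2(2\Dt+2)(2\Dt+3)U_{g-1}+6t^2\sum_{i=0}^gU_iU_{g-i},
\end{equation}
with $U_{-1}=0$. The planar series is $Q_0=uL$ \cite{Tut2,Arq}.

\begin{lemma}\label{lem:delta}
The function $\Delta$ is positive on $[0,t_c)$ and tends to $0$ at $t_c$. Moreover,
\[
\Delta=1-4(1+u)t-12t^2U_0\qquad\text{and}\qquad A(u,t)=\int_t^{t_c}\frac{\sqrt{\Delta(s)}}{2s^2}\,ds .
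\]
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:pq} gives $(1-2p-2q)p'>2pq'$ and $(1-2p-2q)q'>2qp'$, so $\Delta>0$. The series $p,q$ are bounded by $1$, and $\Delta$ is the Jacobian determinant of \eqref{eq:pq}. It therefore vanishes at $t_c$, by the implicit function theorem and Pringsheim's theorem.

By \eqref{eq:CC} for $g=0$, the square of $1-4(1+u)t-12t^2U_0$ is $(1-4(1+u)t)^2-48ut^2+24t^2Q_0$. Substituting \eqref{eq:pq} and $t^2Q_0=pq(1-2p-2q)$ turns this into $\Delta^2$. The first identity follows.

For the second, let $r=1-p-q$ and $\delta=\sqrt\Delta$, and let $\alpha,\beta$ be the two logarithms in \eqref{eq:A}. We have $ut=p(r-q)$ and $(1-2q)^2-\Delta=4pr$, so
\[
ut\,d\alpha=\tfrac{r-q}{2r}\big((1-2q)\,d\delta+2\delta\,dq\big),\qquad
t\,d\beta=\tfrac{r-p}{2r}\big((1-2p)\,d\delta+2\delta\,dp\big).
\]
Also $\delta\,d\delta=-2(r-p)\,dp-2(r-q)\,dq$ and $(r-q)(1-2q)+(r-p)(1-2p)-\Delta=r$. Hence the two expressions add up to $d\delta/2$, and $\partial_tA=-\delta/(2t^2)$. Finally, $A$ vanishes with $\delta$ at $t_c$.
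\end{proof}

We use four other known results.
\begin{itemize}
\item[(R1)] \cite{CD} Rooted maps on $S$ with $E$ edges inject into rooted one-face maps on $S$ with $E$ edges and integer labels on the vertices. The root has label $1$, and labels vary by at most $1$ along edges. A map with $V$ vertices gives $V-1$ even labels.
\item[(R2)] \cite{WL} With $g$ handles, there are $\frac{(4g)!}{4^g(2g+1)!}$ rooted maps with one vertex and one face, and $\frac{2(6g-3)!}{12^gg!(3g-2)!}$ rooted triangulations with one vertex.
\item[(R3)] \cite{MS1} For all $n$ and $S$, we have $|\cG(n,S)|\le K^{n+h}\,n!\,h!$.
\item[(R4)] \cite{BGW}, \cite[Section 2]{GN} Let $B(z,y)$ and $D(z,y)$ be the exponential series of planar blocks and of networks. Let $T$ count rooted $3$-connected planar maps by vertices and edges. Then $Y=D(X,y)$, and
\[
X=xe^{\partial_zB(X,y)},\qquad \partial_yB=\frac{z^2}2\,\frac{1+D}{1+y},\qquad \frac{T(z,D)}{2z^2D}+\frac{zD^2}{1+zD}=\log\frac{1+D}{1+y}.
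\]
\end{itemize}

\subsection{Local convergence}\label{sec:loc}

Rooted maps carry the dual local topology: two maps are close if they agree on all squares within a large dual distance of the root. This space is compact, since infinite degrees are allowed. The events $\{\pp\subset\cdot\}$ are open and closed. The inverse degrees of the root vertex and of the root face are continuous functions. Rooted locally finite multigraphs carry the usual topology, defined by the balls $B_r$.

The \emph{empirical local law} $\cL(M)$ of a finite map is its law when rooted at a uniform flag. For a graph $G$, we define $\cL(G)$ with a uniform vertex. We fix metrics $d$ for weak convergence, and use the same symbol for a random object and its law. Random variables $\xi_S$ converge \emph{exponentially fast} to $\xi$ if, for every $\varepsilon>0$, there is $c>0$ such that $\Pf(d(\xi_S,\xi)>\varepsilon)\le e^{-ch}$ for $h$ large.

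If graphs with $n$ vertices converge locally, then adding or deleting $o(n)$ vertices and edges does not change the limit. Indeed, a given vertex is within distance $r$ of at most $R^{r+1}$ vertices whose ball of radius $r+1$ has fewer than $R$ edges.

\subsection{Cores}\label{sec:cores}

Assume $h\ge2$, so that the universal cover of a map on $S$ is a plane map. A map on $S$, or a plane map, is \emph{irreducible} if the graph of its universal cover is simple and $3$-connected. The map itself may have loops and multiple edges. Its vertices and faces have degree at least $3$, so $E\le 3V+3h$ in the finite case.

A \emph{map network} is a rooted non-separable planar map with at least two edges, deprived of its root edge. To \emph{decorate} a map is to replace each edge by a map network, and then to insert a rooted planar map, possibly edgeless, in each corner. In terms of gluings, each square becomes a patch of perimeter $4$, and a patch of perimeter $2$ may be inserted between matched sides. We identify the flags of the original map with the boundary sides of the patches of perimeter $4$.

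We will also insert vertex and edge gadgets in an irreducible map $C$, which gives a multigraph $G$. The \emph{frame} of this construction is the following structure on $G$:
\begin{itemize}
\item[(a)] the set of vertices of $C$;
\item[(b)] at each of them, the sets of half-edges of $G$ that replace the half-edges of $C$, with their cyclic order up to reversal;
\item[(c)] for each edge of $C$, one bit saying how the faces match the two corners at one end with the two corners at the other end.
\end{itemize}
The graph $G$ and its frame determine $C$ and the gadgets.

The first part of the next lemma is a version of the decompositions used in \cite{CFGMN,BG}.

\begin{lemma}\label{lem:core}
\begin{enumerate}
\item Every map on $S$ is obtained in a unique way by decorating an irreducible map on $S$, called its \emph{core}.
\item A plane map is obtained in at most one way by decorating an irreducible plane map.
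\item If $G$ is obtained by inserting gadgets in an irreducible plane map, then $G$ determines the frame.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider first items 2 and 3. By Menger's theorem, the vertices of the core are exactly those that cannot be separated from infinity by deleting at most two other vertices. Each component of the remaining vertices has one or two neighbours. It accordingly belongs to a vertex or to an edge of the core, and this edge is determined because the core is simple. This proves item 2, and gives (a) and (b) up to the cyclic orders. The cyclic orders and (c) are given by Whitney's theorem, which holds for infinite $3$-connected planar graphs \cite{Imr}. Uniqueness in item 1 follows by lifting.

For existence, let $\widetilde M$ be the universal cover. It is one-ended, and the deck group has finitely many orbits. So the finite components obtained by deleting one vertex have bounded size. The block tree then contains no infinite ray, and $\widetilde M$ has exactly one infinite block $\widetilde B$. A cycle outside $\widetilde B$ meets it in at most one vertex, and the rest of $\widetilde B$, being connected and infinite, lies outside the cycle. Hence $\widetilde M$ is obtained by inserting finite planar maps in the corners of $\widetilde B$.

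Call a finite connected set $F$ of vertices of $\widetilde B$ \emph{flat} if its set $\partial F$ of outer neighbours has two elements. These two vertices lie on a common face, so flat sets have bounded size. If two flat sets intersect, their union is flat, by $2$-connectivity and the inequality
\[
|\partial(F\cup F')|+|\partial(F\cap F')|\le|\partial F|+|\partial F'|.
\]
The union is also flat if they are disjoint and adjacent, since each then contains a neighbour of the other. Thus maximal flat sets are disjoint and non-adjacent.

Let $z,z'$ be vertices lying in no flat set. Gather the edges $zz'$ and the maximal flat sets with boundary $\{z,z'\}$, if there are any. The rest of $\widetilde B-\{z,z'\}$ is connected and infinite, so it lies in the outer face of what we have gathered. We have therefore gathered a map network. Replacing every such network by an edge gives a simple plane map. It is $3$-connected, since a finite set with at most two neighbours would come from a flat set.

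The deck group respects this construction. It acts freely and has no torsion, so none of its non-trivial elements preserves a network. The decomposition thus descends to $S$.
\end{proof}

Tutte's decomposition of a rooted planar map along its root block \cite{Tut1} shows that $N(u,t)$ in \eqref{eq:N} is the series of map networks, with weight $u$ per non-pole vertex and $tL^2$ per edge. Indeed, the root block is empty, a loop, a bridge, or a network with its root edge, so $L=1+(1+u)tL^2+utL^2N$. In particular, $N$ is analytic and $\partial_tN>0$.

Define $\Zi_S$ like $Z_S$, summing over irreducible maps only. Lemma~\ref{lem:core} gives
\begin{equation}\label{eq:subst}
Z_S(u,t)=\Zi_S\big(u,N(u,t)\big).
\end{equation}
Given the core of $M_S$, the patches placed at its edges and at its corners are independent. Their laws are fixed and their sizes have exponential moments. Finally, substituting networks in a $3$-connected planar map deprived of its root edge gives distinct networks. So $T(u,N(u,t))$ is finite for $t<t_c(u)$.

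\section{Combinatorial estimates}\label{sec:est}

In this section and the next, $u>0$ and $0<t<t_c(u)$ are fixed.

\begin{lemma}\label{lem:coarse}
Let $s\in(0,1)$ satisfy $t/s^2<t_c$. For every $h\ge0$, the total weight of rooted maps of Euler genus $h$ is at most $K\,h!\,\big(4t/(1-s)^2\big)^h$. For non-orientable $S$, we have $Z_S\ge h!\,(4t)^he^{-o(h)}$.
\end{lemma}

\begin{proof}
We use (R1). A one-face map of Euler genus $h$ consists of a spanning plane tree, with $k$ edges say, and $h$ further edges. Given the tree, the number of ways to add these edges is at most
\[
\binom{2k+2h}{2h}(2h-1)!!\,2^h\le s^{-2k}(1-s)^{-2h}\,4^hh!.
\]
Give labelled plane trees the weight $t$ per edge and $u$ per even label. Decomposing at the root and comparing with \eqref{eq:pq} shows that their series is $p/t$ or $q/t$, according to the parity of the root label. It converges at $t/s^2$, and the upper bound follows.

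For the lower bound, glue the sides of a $2h$-gon in pairs, uniformly among the $2^h(2h-1)!!$ possibilities. Reveal the gluings met while turning around a given corner. The vertex can close within $j$ steps only if some side is matched with a neighbour of a side already met. This has probability $O(j^2/h)$, so the mean number of vertices is $o(h)$. A proportion $2^{-h}$ of the gluings are orientable. Hence most gluings are non-orientable, with Euler genus between $h-o(h)$ and $h$. Adding $o(h)$ twisted loops in the root corner makes them maps on $S$.
\end{proof}

\begin{proposition}\label{prop:orient}
For orientable $S$, we have $Z_S(u,t)=h!\,A(u,t)^{-h}e^{o(h)}$.
\end{proposition}

\begin{proof}
Write $h=2g$. Factors that are polynomial in the number of edges can be absorbed by an arbitrarily small change of $t$, and $A$ is continuous. We may therefore ignore such factors, and work with $U_g$.

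\emph{Upper bound.} The series $1-\Delta$ has non-negative coefficients and no constant term. So \eqref{eq:CC} and Lemma~\ref{lem:delta} give, for $g\ge1$,
\begin{equation}\label{eq:upper}
U_g\le\frac{t^2}{\Delta}\Big((2\Dt+2)(2\Dt+3)U_{g-1}+6\sum_{i=1}^{g-1}U_iU_{g-i}\Big).
\end{equation}
Fix $0<t_0<t_1<t_c$ and $\varepsilon\in(0,1)$. On $[t_0,t_1)$ put $F(t)=(1-\varepsilon)(A(t)-A(t_1))$, and let $s_g=\sup_{[t_0,t_1)}U_gF^{2g}/(2g)!$. Lemma~\ref{lem:coarse} gives $s_g\le K^g$ for $g\ge1$.

We claim that if a series $U$ with non-negative coefficients satisfies $U\le F^{-k}$ on $[t_0,t_1)$, then, uniformly as $k\to\infty$,
\begin{equation}\label{eq:deriv}
(2\Dt+2)(2\Dt+3)U\le(4+o(1))\,R^2F^{-k},\qquad\text{where } R=k|\Dt F|/F.
\end{equation}
Given $\eta>0$, choose $\lambda>0$ such that $z^2\le(1+\eta)^2+\eta e^{\lambda(z-1)}$ for all $z\ge0$. Then
\[
\Dt^2U(t)\le R^2\big((1+\eta)^2U(t)+\eta e^{-\lambda}U(te^{\lambda/R})\big).
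\]
The function $\Dt F$ is continuous and does not vanish on $[t_0,t_1]$. Hence, uniformly in $t$, we have $R\to\infty$ and $F(te^{\lambda/R})=F(t)\big(1-(\lambda+o(1))/k\big)$, with $te^{\lambda/R}<t_1$. So $U(te^{\lambda/R})\le(1+o(1))e^\lambda F(t)^{-k}$. Letting $\eta\to0$ bounds $\Dt^2U$, and the lower order terms are negligible because $R\to\infty$. This proves \eqref{eq:deriv}.

We have $4t^2(\Dt F)^2/\Delta=(1-\varepsilon)^2$. For $g$ large, \eqref{eq:upper} and \eqref{eq:deriv} thus yield
\[
s_g\le(1-\varepsilon)s_{g-1}+K\sum_{1\le i\le g/2}s_is_{g-i}\binom{2g}{2i}^{-1}.
\]
Note that $\binom{2g}{2i}\ge(g/i)^{2i}$. For $\delta$ small, the terms with $i\le\delta g$ therefore contribute $o(1)\max_{i<g}s_i$. Suppose that $\rho=\limsup s_g^{1/g}>1$. The other terms have $\binom{2g}{2i}\ge4^{\delta g}$, so they contribute at most $\rho_1^g$ for some $\rho_1\in(1,\rho)$. Then $s_g\le(1-\varepsilon/2)\max_{i<g}s_i+\rho_1^g$, which gives $s_g=O(\rho_1^g)$, a contradiction. Hence $U_g(t_0)\le(2g)!\,F(t_0)^{-2g}e^{o(g)}$. Now let $\varepsilon\to0$ and $t_1\to t_c$.

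\emph{Lower bound.} We read the recurrence as a sum over walks; see \cite{EFLW} for a systematic use of this idea. Let $\Gamma(t)=t^2/\Delta=\sum_{k\ge2}\gamma_kt^k$. Define $b_0=u$ and $b_g=\Gamma\cdot(2\Dt+2)(2\Dt+3)b_{g-1}$. Drop the terms $1\le i\le g-1$ in \eqref{eq:CC}. Since $\frac{2k+1}{2k+2}\ge\frac k{k+1}$, induction on $k$ gives $(k+1)[t^k]U_g\ge[t^k]b_g$. It suffices to bound $b_g(t)$ from below.

For $z\in(0,1]$, define $\tau(z)\in[t,t_c)$ by $A(\tau(z))=zA(t)$, and put $\psi=\big(A(t)\sqrt{\Gamma(\tau)}\big)^{-1}$. From $\Dt A=-1/(2\sqrt\Gamma)$ we get
\[
(\log\tau)'=-2/\psi,\qquad \psi'=(\Dt\log\Gamma)(\tau),\qquad\psi(0+)=0.
\]
In particular, $\psi'$ is positive, decreasing and integrable. Let $\tau_i=\tau(i/g)$. Take independent variables $\xi_i$ with $\Pf(\xi_i=k)=\gamma_k\tau_i^k/\Gamma(\tau_i)$, and let $\Sigma_i=\xi_1+\dots+\xi_i$. Then
\[
b_g(t)\ge u\,\Ef\prod_{i=1}^g(2\Sigma_{i-1}+2)^2\,\Gamma(\tau_i)\,(t/\tau_i)^{\xi_i}.
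\]
We have $\Ef\xi_i=\psi'(i/g)$, and for each $\eta>0$ the variances are bounded over $i\ge\eta g$. So $\Sigma_{\lfloor zg\rfloor}/g\to\psi(z)$ in probability. We apply Jensen's inequality and then Fatou's lemma, which is allowed because $\Sigma_{i-1}+1\ge i$ and $\Gamma(\tau_i)\ge\Gamma(t)$:
\[
\liminf\frac1g\log\frac{b_g(t)}{g^{2g}}\ge\int_0^1\log\big(4\psi^2\Gamma(\tau)\big)\,dz+\int_0^1\psi'\log\frac t\tau\,dz=2\log\frac2{A(t)}-2.
\]
The last integral was computed by parts. Stirling's formula concludes.
\end{proof}

For surfaces of both kinds we now know that $Z_S\ge K^{-h}h!$. Lemma~\ref{lem:coarse}, applied at a slightly larger $t$, then gives
\begin{equation}\label{eq:expmom}
\Ef\,e^{cE(M_S)}\le K^h.
\end{equation}
Since $(4E)^{d-1}\le K^dd!\,e^{cE}$, it also gives, for all $h\ge0$ and $d\ge1$,
\begin{equation}\label{eq:marked}
\sum w(M)\le K^{d+h}\,d!\,h!,
\end{equation}
where the sum is over maps of Euler genus $h$ with $d$ ordered marked flags.

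\section{Local limit of the maps $M_S$}\label{sec:maps}

\subsection{The Markov property within one sample}

\begin{lemma}\label{lem:switch}
Let $\pp,\pp'$ be two patches with the same perimeter, or two rings with the same perimeters. Then
\[
\frac1{E(M_S)}\Big(\frac{\occ_\pp(M_S)}{w(\pp)}-\frac{\occ_{\pp'}(M_S)}{w(\pp')}\Big)\longrightarrow0\quad\text{exponentially fast.}
\]
\end{lemma}

\begin{proof}
Fix a colour-preserving identification of the boundaries of $\pp$ and $\pp'$ that extends to a homeomorphism. Replacing $\pp$ by $\pp'$ is then a bijection from the rooted maps on $S$ containing $\pp$ to those containing $\pp'$. It multiplies weights by $w(\pp')/w(\pp)$. Let
\[
F=\frac{\occ_\pp}{w(\pp)}-\frac{\occ_{\pp'}}{w(\pp')}-\varepsilon E.
\]
A square has at most four neighbours, so the replacement changes $F$ by at most $K$. For any function $\varphi$ not depending on the root, $Z_S\,\Ef[\occ_\pp\varphi]$ is the sum of $w\varphi$ over rooted maps containing $\pp$. Therefore
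\[
\Ef\big[\occ_\pp e^{\lambda F}\big]/w(\pp)\le e^{K\lambda}\,\Ef\big[\occ_{\pp'}e^{\lambda F}\big]/w(\pp').
\]
These expectations are finite for small $\lambda\ge0$, by \eqref{eq:expmom}. Recall that $\occ_{\pp'}\le4E$ and $E\ge h$. For $\lambda$ at most some $\lambda_0>0$ independent of $S$, we get
\[
\frac d{d\lambda}\Ef e^{\lambda F}\le\Big(\frac{4(e^{K\lambda}-1)}{w(\pp')}-\varepsilon\Big)\Ef\big[Ee^{\lambda F}\big]\le-\frac{\varepsilon h}2\,\Ef e^{\lambda F}.
\]
Hence $\Pf(F\ge0)\le e^{-\varepsilon\lambda_0h/2}$. Exchanging $\pp$ and $\pp'$ gives the other bound.
\end{proof}

\subsection{Planarity and one-endedness}

For each perimeter, fix one patch, called a \emph{cap}. Suppose that a map on $S$ contains $k\ge1$ disjoint copies of a ring $\rr$. Replace each copy by two caps, one for each boundary cycle. This produces a collection of maps. Let $\mathcal H$ be the connected multigraph with one vertex for each of these maps, and one edge for each copy of $\rr$, joining the maps that contain its two caps. Let $\beta$ be the cycle rank of $\mathcal H$, and let $j$ be the number of its vertices that are not spheres. We call $\beta+j$ the \emph{defect} of the family of copies.

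The next lemma uses the many-copies argument of \cite{Lio}.

\begin{lemma}\label{lem:defect}
Fix $\varepsilon,K_0>0$, a ring and a band. Each of the following events has probability at most $e^{-ch\log h}$ for $h$ large:
\begin{enumerate}
\item $M_S$ contains a family of at most $K_0h$ disjoint copies of the ring, with defect at least $\varepsilon h$;
\item $M_S$ contains at least $\varepsilon h$ disjoint copies of the band.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $k,\beta,j$, and let $a=k+1-\beta$ be the number of vertices of $\mathcal H$. Order the $k$ copies and mark the roots of the $2k$ caps. The replacement is then injective, and it changes weights by a factor at most $K^k$. Each replacement raises the Euler characteristic by $2$, so the Euler genera of the resulting maps satisfy $\sum h_i=h-2\beta$.

Let $d_i\ge1$ be the number of caps in the $i$-th map. By \eqref{eq:marked}, the expected number of families with these parameters is at most
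\[
\frac{K^k}{Z_S\,k!}\sum_{(d_i),(h_i)}\frac{(2k)!}{a!\prod d_i!}\prod_{i=1}^aK^{d_i+h_i}d_i!\,h_i!.
\]
The sum has at most $K^{h+k}$ terms. Since $j$ of the $h_i$ are positive,
\[
\prod h_i!\le\frac{(h-2\beta)!}{j!}\le\frac{h!}{(2\beta)!\,j!}.
\]
Also $(2k)!/(k!\,a!)\le8^k\beta!$. Using $Z_S\ge K^{-h}h!$, we obtain the bound $K^{h+k}/(\beta!\,j!)$. Summing over $k,\beta,j$ proves item 1.

Replacing $k$ bands by caps gives one map of Euler genus $h-k$ with $k$ marks. The same computation bounds the expected number of families by $K^{h+k}(h-k)!/h!\le K^{h+k}/k!$. Take $k=\lceil\varepsilon h\rceil$.
\end{proof}

Call a deterministic sequence of maps with $h\to\infty$ \emph{regular} if it has the following properties:
\begin{itemize}
\item $E=O(h)$;
\item the convergence in Lemma~\ref{lem:switch} holds for all $\pp,\pp'$;
\item for each ring, the largest defect of a family of disjoint copies is $o(h)$;
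\item for each band, the number of copies is $o(h)$.
\end{itemize}

\begin{proposition}\label{prop:oneend}
Let $M_\infty$ be a limit of the empirical laws of a regular sequence. Almost surely, $M_\infty$ contains no band, and for every ring $\rr\subset M_\infty$, one of the holes of $\rr$ is closed in $M_\infty$ by a filling.
\end{proposition}

\begin{proof}
The claim about bands is immediate. By regularity, $\Pf(\rr'\subset M_\infty)/w(\rr')$ depends only on the perimeters of the ring $\rr'$. Gluing caps into both holes of a ring gives a planar map with three marked flags. So \eqref{eq:marked} shows that, summing over rings with given perimeters,
\begin{equation}\label{eq:rings}
\sum_{\rr'}\Pf(\rr'\subset M_\infty)<\infty.
\end{equation}

Suppose that the second claim fails for some $\rr$. The event that $\rr$ is present and that neither hole has a filling with at most $R$ squares is open and closed. Moreover, each copy of $\rr$ meets boundedly many others. So we can find $R_h\to\infty$ and, in each map of the sequence, $k\ge ch$ disjoint copies of $\rr$ such that none of their holes has a filling with at most $R_h$ squares.

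Consider the graph $\mathcal H$ of this family. A leaf that is a sphere provides a filling, so it contains more than $R_h$ squares of the map. As $E=O(h)$ and $j=o(h)$, there are $o(h)$ leaves. The vertices of degree at least $3$ have total degree at most
\[
3\sum_{\deg\ge3}(\deg-2)=3\big(\#\{\text{leaves}\}+2\beta-2\big)=o(h).
\]
The edges of $\mathcal H$ can thus be divided into $o(h)$ paths whose inner vertices are spheres with exactly two caps.

Fix $R$. For $h$ large, these paths contain at least $k/(2R)$ edge-disjoint segments with $R$ edges. The $R$ copies of $\rr$ along a segment, together with the $R-1$ annuli between them, form a ring whose perimeters are among those of $\rr$. These rings are disjoint, so at least half of them have between $R$ and $4RE/k\le KR$ squares. We may root each of them at any of its flags. Hence $\sum\occ_{\rr'}\ge k$, where the sum is over the finitely many rings with these perimeters and sizes.

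In the limit, the rings with at least $R$ squares contribute at least $\liminf k/(4E)>0$ to the sums \eqref{eq:rings}. This bound does not depend on $R$, which is a contradiction.
\end{proof}

\subsection{$\mathbb M_{u,t}$ as the limit of $M_S$}

We identify the limit by a peeling argument of the kind used in \cite{AR,Cur}, in the edge-by-edge form of \cite{Budd}. Let $W_0=1+u$. For $i\ge1$, let $W_i$ be twice the total weight of the fillings of a hole of perimeter $2i$.

\begin{proposition}\label{prop:ident}
All regular sequences have the same local limit $\mathbb M_{u,t}$. It is a plane map, and it satisfies \eqref{eq:markov} with
\begin{equation}\label{eq:C}
C_1=1,\qquad C_\ell=tC_{\ell+1}+\sum_{i=0}^{\ell-2}W_i\,C_{\ell-1-i}\quad(\ell\ge1).
\end{equation}
\end{proposition}

\begin{proof}
Let $M_\infty$ be a subsequential limit. It is infinite. By regularity, it satisfies \eqref{eq:markov} for some numbers $C_\ell$.

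Suppose that $\pp\subset M_\infty$ is a patch of perimeter $2\ell$, and pick a free side. It is matched either with a new square or with another free side. That side cannot be at even distance along the hole, since this would create a band. If it is at odd distance, the hole splits into two holes whose half-perimeters add up to $\ell-1$. Here a hole of perimeter $0$ is a closed vertex, of weight $u$ or $1$ according to its colour. By Proposition~\ref{prop:oneend}, and because $M_\infty$ is infinite, exactly one of the two holes is closed or has a filling.

So, almost surely, exactly one of the resulting larger patches is contained in $M_\infty$. Summing their probabilities gives the recurrence in \eqref{eq:C}. The patch made of a single square gives $tC_2=1$, hence $C_1=1$. This determines all the $C_\ell$.

Iterate this step, always choosing a free side of an oldest square. We obtain a Markov chain of patches with known transitions, and it exhausts $M_\infty$. So the law of $M_\infty$ is determined.

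Now fix a black or white vertex on the boundary of the current patch, and keep choosing a side next to it. When $\ell\ge2$, the vertex is closed at the next step with probability at least $\min(1,u)C_{\ell-1}/C_\ell\ge\min(1,u)\,t$. When $\ell=1$, the next step leads to $\ell=2$. Hence all degrees are finite. The surface is then an increasing union of discs whose interiors cover it, so it is the plane.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:maps}]
Consider events of probability $e^{-o(h)}$ along a sequence of surfaces. Regularity consists of countably many conditions. By \eqref{eq:expmom} and Lemmas~\ref{lem:switch} and~\ref{lem:defect}, each of them fails, at any fixed precision, with exponentially small probability. A diagonal extraction thus gives a regular sequence of maps lying in the events. In particular, regular sequences exist. By Proposition~\ref{prop:ident}, the events cannot be $\{d(\cL(M_S),\mathbb M_{u,t})>\varepsilon\}$.
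\end{proof}

\subsection{Combinatorial consequences}

\begin{proposition}\label{prop:pressure}
For all surfaces, $Z_S(u,t)=h!\,\big(\varkappa(S)/A(u,t)\big)^he^{o(h)}$.
\end{proposition}

\begin{proof}
Euler's formula reads
\[
\frac{h-2}{E}=1-\int\Big(\frac2{\deg(\text{root vertex})}+\frac2{\deg(\text{root face})}\Big)\,d\cL(M_S).
\]
By Theorem~\ref{thm:maps} and \eqref{eq:expmom}, the quantity $h^{-1}\Dt\log Z_S=\Ef[E]/h$ therefore has a limit that does not depend on orientability. By Proposition~\ref{prop:orient} and convexity in $\log t$, this limit is $-\Dt\log A$. Integrating, we get for $t'<t$
\[
\frac1h\log\frac{Z_S(u,t)}{Z_S(u,t')}\longrightarrow\log\frac{A(u,t')}{A(u,t)}.
\]
Let $S$ be non-orientable, and let $t'\to0$. By Lemma~\ref{lem:coarse}, all limit points of $(Z_S(u,t')/h!)^{1/h}$ are $(4+o(1))t'$. On the other hand, $A(u,t')\sim1/(2t')$. The result follows.
\end{proof}

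\section{Local limit of uniform graphs}\label{sec:graphs}

\subsection{From maps to cores}

\begin{proposition}\label{prop:core}
The map $\mathbb M_{u,t}$ is almost surely a decoration of an irreducible plane map. Let $\mathbb I_{u,t}$ be this core, conditionally on the root being one of its flags. Then the empirical law of the core $C_S$ of $M_S$ converges exponentially fast to $\mathbb I_{u,t}$.
\end{proposition}

\begin{proof}
Consider events depending on $C_S$, of probability $e^{-o(h)}$ along a sequence of surfaces. By Theorem~\ref{thm:maps}, $\cL(M_S)$ still converges in probability to $\mathbb M_{u,t}$ conditionally on them. So we can pick maps $c_S$ in these events such that the same holds conditionally on $C_S=c_S$. By compactness, we may assume that $\cL(c_S)$ converges to the law of some map $I$.

The patches decorating $c_S$ are independent and their sizes have finite variance. A dual ball of fixed radius depends on boundedly many of them. By Chebyshev's inequality, $\cL(M_S)$ converges in probability to the law of an independently decorated copy of $I$, re-rooted with the usual size bias in the patches next to the root. This law is therefore $\mathbb M_{u,t}$. Conditionally on its root being a flag of $I$, we recover $I$ with its original law.

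Decorating does not decrease degrees and does not change the surface, so $I$ is a plane map. Suppose that $I$ has a loop, a multiple edge, or a finite set of vertices with at most two neighbours. This is visible in the interior of some patch. If it happens with positive probability, such a patch occurs in $c_S$ for $h$ large. Being a disc, it lifts to the universal cover of $c_S$, which contradicts irreducibility. Hence $I$ is irreducible, and Lemma~\ref{lem:core} identifies its law as $\mathbb I_{u,t}$.

Applying this to the sure event proves the first claim. It also shows that the events cannot be $\{d(\cL(C_S),\mathbb I_{u,t})>\varepsilon\}$, which proves the second.
\end{proof}

\subsection{From cores to graphs}

Fix $(x,y)\in\mathcal D$. Let $u=X$, and let $t$ satisfy $N(u,t)=Y$. A \emph{configuration} $\omega$ on $S$ consists of a rooted irreducible map $C$ on $S$, a gadget for each of its vertices and edges, and a labelling of all resulting vertices by $1,\dots,n$. It defines a connected labelled multigraph $G(\omega)$, which embeds in $S$ and carries a frame. If $G(\omega)$ has $m$ edges, we give $\omega$ the weight $x^ny^m/(4E(C)\,n!)$. By \eqref{eq:subst} and Proposition~\ref{prop:pressure}, the total weight is
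\begin{equation}\label{eq:total}
\Zi_S(X,Y)=\Theta_S\,e^{o(h)},\qquad\text{where }\Theta_S=h!\,\big(\varkappa(S)/\Lambda(x,y)\big)^h.
\end{equation}
Let $\omega_S$ be a configuration sampled according to these weights. Its core is distributed as $C_S$. Its gadgets are independent, and their sizes have exponential moments.

Let $\varphi$ be a function of a rooted framed graph. For a flag $f$ of the core, with edge $e$ and vertex $v$, put
\[
\Phi_\varphi(f)=\frac14\sum_{z\in\text{gadget}(e)}\varphi(G,z)+\frac1{2\deg v}\sum_{z\in\text{gadget}(v)}\varphi(G,z).
\]
The poles are excluded from the first sum, and $\deg v$ is the degree in the core. In a finite configuration, $\sum_f\Phi_\varphi(f)=\sum_z\varphi(G,z)$. Now insert independent gadgets in $\mathbb I_{u,t}$, and let $f$ be its root. We define the framed graph $\mathbb G_{x,y}$ by
\begin{equation}\label{eq:defG}
\Ef\,\varphi(\mathbb G_{x,y})=\Ef\,\Phi_\varphi(f)\big/\Ef\,\Phi_1(f).
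\end{equation}
A framed ball of radius $r$ records (a) and (b) within distance less than $r$ of the root. It also records (c) for the core edges whose gadget, poles included, lies within that distance.

\begin{proposition}\label{prop:config}
Let $a=-x\,\partial_x\log\Lambda$ and $b=-y\,\partial_y\log\Lambda$. For $\omega_S$, the following convergences hold exponentially fast:
\[
n/h\to a,\qquad m/h\to b,\qquad \cL(G(\omega_S))\to\mathbb G_{x,y}\ \text{ with frames}.
\]
The pair $(a,b)$ belongs to $\mathcal R=\{(a,b):a>0,\ a+1<b<3a+3\}$. Moreover, the degrees in $G(\omega_S)$ satisfy $\Ef\sum_z\deg(z)^2=O(h)$.
\end{proposition}

\begin{proof}
The estimate \eqref{eq:total} holds near $(x,y)$, and $\Lambda$ is analytic. Chernoff's bound gives the first two convergences.

The core satisfies $V+h-1\le E\le3V+3h$. A gadget that adds $k$ vertices adds between $k$ and $3k$ edges. With high probability, at least $ch$ edge gadgets are triangles, which add one vertex and two edges. Hence $(a,b)\in\mathcal R$.

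Write $E=E(C_S)$. The ratio $V(C_S)/4E$ is the integral of $1/(2\deg v)$ against $\cL(C_S)$. So Proposition~\ref{prop:core} and Cram\'er's theorem show that $n/4E\to\Ef\Phi_1$ exponentially fast.

Let $\varphi$ be an indicator depending on the framed ball of radius $r$. Let $\Phi^R_\varphi(f)$ be $\min(\Phi_\varphi(f),R)$ if all core vertices within distance $r+2$ of $v$ have degree at most $R$, and $0$ otherwise. Given the core, each gadget affects boundedly many of the $\Phi^R_\varphi(f)$. The conditional mean of $\Phi^R_\varphi(f)$ is a continuous function of $(C_S,f)$. By the bounded differences inequality and Proposition~\ref{prop:core},
\[
\frac1{4E}\sum_f\Phi^R_\varphi(f)\longrightarrow\Ef\,\Phi^R_\varphi\quad\text{exponentially fast.}
\]
Taking $R$ large, we see that $\frac1n\sum_z\varphi(G,z)\ge\Ef\varphi(\mathbb G_{x,y})-\varepsilon$ outside an event of exponentially small probability. The same holds for $1-\varphi$, which proves the third convergence.

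For the last claim, take a rooted map whose root vertex has degree at least $j\ge1$. Split this vertex into two adjacent vertices, the root vertex keeping its first $j$ half-edges. This operation is injective, preserves the surface, multiplies the weight by $ut$, and makes the root degree $j+1$. Summing over $j$ gives
\[
ut\sum w(M)\deg(\text{root vertex})\le\sum w(M),
\]
with both sums over rooted maps on $S$. Equivalently, $\Ef\sum_v\deg(v)^2\le2\,\Ef[E(M_S)]/(ut)$ in $M_S$, which is $O(h)$ by \eqref{eq:expmom}. Degrees in the core are at most those in $M_S$. Since gadget sizes have all moments, the bound passes to $G(\omega_S)$.
\end{proof}

\subsection{Choice of the parameters}

We will use the following elementary fact. The cube of a path with $k\ge3$ vertices is planar, has $3k-6$ edges and has degrees at most $6$. Each of its connected spanning subgraphs has at least $k!/K^k$ distinct labellings.

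\begin{lemma}\label{lem:param}
For $(a,b)\in\mathcal R$, the function $J=-\log\Lambda-a\log x-b\log y$ has a unique minimizer in $\mathcal D$. Its minimum $\Psi(a,b)$ is continuous on $\mathcal R$. For $a>0$, the restriction of $J$ to $\mathcal D\cap\{y=1\}$ also has a unique minimizer.
\end{lemma}

\begin{proof}
Convexity always refers to logarithmic coordinates. Let $\Pi(u,v)=\lim\frac1h\log(\Zi_S(u,v)/h!)$, along orientable surfaces. It equals $-\log A(u,t)$ if $v=N(u,t)$ with $t<t_c(u)$. Otherwise it is infinite, by monotonicity and because $A\to0$ at $t_c$. So $\Pi$ is non-decreasing and convex, is finite on an open set, and blows up at the boundary of this set. In particular it is lower semicontinuous.

The maps in (R2) are irreducible, since their universal covers are regular tilings. They have $h$ and $3h-3$ edges respectively. Hence $\Pi(u,v)\ge\phi(v)-K$, where $\phi(v)=\max(\log v,3\log v)$.

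Extend $-\log\Lambda$ to all $x,y>0$ by $P=\Pi(X,Y)$, with $P=\infty$ if $X$ or $Y$ diverges. This function is convex, as a limit of logarithms of positive series. The series $X,Y$ are lower semicontinuous and $Y\ge y+y^2X$, so $P$ is lower semicontinuous and $P\ge\phi(y)-K$. From $E\le3V+3h$ we get $\Pi(u/s^3,sv)\le\Pi(u,v)+3\log s$ for $s\ge1$. Hence, for every $y$, the value $P(x,y)$ is finite when $x$ is small.

Paths and their cubes show that $X<\infty$ forces $\log x+\phi(y)\le K$. Moreover,
\[
J\ge\big[(a+1)\phi(y)-b\log y\big]-a\big[\log x+\phi(y)\big]-K.
\]
Since $a+1<b<3a+3$, the sublevel sets of $J$ are compact. Let $(x,y)$ be a minimizer. Then $\Pi(X,Y)<\infty$. To prove that $(x,y)\in\mathcal D$, it remains to show that $X$ and $Y$ converge near $(x,y)$.

As $E\ge h$, we have $\Pi(u,v)-\Pi(u',v')\ge\log(v/v')$ for $u'\le u$ and $v'\le v$. Minimality then gives $Y(x,y)/Y(x',y)\le(x/x')^a$ for $x'<x$. So $\partial_xY=\partial_zD(X,y)\,\partial_xX$ is finite, and both factors are finite.

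Write the last equation of (R4) as $F(z,D)=0$. The function $F$ is analytic near $(X,Y)$, because $T$ converges there. We have $\partial_zF>0$ and $\partial_zF+\partial_DF\,\partial_zD=0$, so $\partial_DF\ne0$. By the implicit function theorem and Pringsheim's theorem, $D(\cdot,y)$ converges beyond $X$. So does $B(\cdot,y)$, by the second equation of (R4). The map $z\mapsto ze^{-\partial_zB(z,y)}$ has derivative $1/\partial_xX\ne0$ at $z=X$. The same two theorems show that $X(\cdot,y)$, and hence $Y(\cdot,y)$, converges beyond $x$. Gadgets satisfy $m\le3n+1$, so both series converge near $(x,y)$.

The minimizers thus form a compact convex subset of the open set $\mathcal D$. If it contained a segment, analyticity would extend that segment beyond its endpoints. So the minimizer is unique. The function $\Psi$ is concave and finite on $\mathcal R$, hence continuous. The same proof applies on the line $y=1$, since only $x$ was varied when we used minimality.
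\end{proof}

\subsection{Atypical graphs are exponentially rare}

Let $(x,y)\in\mathcal D$, and let $a,b$ be as in Proposition~\ref{prop:config}. We give a graph on $\{1,\dots,n\}$ with $m$ edges the weight $x^ny^m/n!$.

\begin{proposition}\label{prop:upper}
Suppose that $n/h\to a$. The total weight of $\cG(n,S)$ is at most $\Theta_Se^{o(h)}$. For every $\varepsilon>0$, the graphs in $\cG(n,S)$ with
\[
d(\cL(G),\mathbb G_{x,y})+|m/n-b/a|>\varepsilon
\]
have total weight at most $\Theta_Se^{-ch}$ for $h$ large.
\end{proposition}

\begin{proof}
We start with connected graphs. Such a graph has a cellular embedding in a surface $S'$ of Euler genus $h'\le h$, which is orientable if $S$ is \cite{MT}. By (R3), the graphs with $h'\le h/2$ have weight at most $\Theta_Se^{-ch\log h}$.

If $h'>h/2$, apply Lemma~\ref{lem:core} to the embedding, and forget the embeddings of the decorations. This writes the graph as $G(\omega)$ for a configuration $\omega$ on $S'$. So a set $\mathcal B$ of such graphs has weight at most
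\[
2n^2\sum_{S'}\Zi_{S'}(X,Y)\,\Pf\big(G(\omega_{S'})\in\mathcal B\big).
\]
Here $\Theta_{S'}\le\Theta_S$ for $h$ large. Both claims now follow, for connected graphs, from \eqref{eq:total} and Proposition~\ref{prop:config}.

For general graphs we use the double counting of \cite{MSW}. The class $\cG(n,S)$ is closed under adding an edge between two components \cite{McD}. Let $w_k$ be the weight of its graphs with $k$ components. A graph with $k+1$ components admits at least $k(n-k)$ such additions, and a graph with $k$ components has at most $n-k$ bridges. Hence $w_{k+1}\le w_k/(ky)$, and the total weight is at most $e^{1/y}w_1$.

The same inequality shows that graphs with more than $n/\sqrt{\log n}$ components have superexponentially small relative weight. Each other graph can be made connected by adding $o(n)$ edges. This operation is $e^{o(n)}$-to-one and changes weights by a factor $e^{o(n)}$. It does not affect local limits or $\lim m/n$. So it sends graphs that are $\varepsilon$-atypical to graphs that are $\varepsilon'$-atypical, for some $\varepsilon'>0$ and $n$ large.
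\end{proof}

\subsection{A graph has few typical frames}

\begin{proposition}\label{prop:lower}
Suppose that $(n/h,m/h)\to(a,b)\in\mathcal R$. The number of connected graphs in $\cG(n,m,S)$ is at least $n!\,h!\,\varkappa(S)^h\,e^{h\Psi(a,b)-o(h)}$.
\end{proposition}

\begin{proof}
Let $(x,y)$ be the minimizer in Lemma~\ref{lem:param}. It is a critical point of $J$, so Proposition~\ref{prop:config} holds with the given $a$ and $b$.

\emph{Step 1: making the graph simple.} Since $\mathbb I_{u,t}$ is simple and locally finite, the number of edges of $C_S$ that are loops or multiple edges is $o(h)$ in probability. Replace their gadgets by paths with three edges. The resulting graph is simple. The gadgets removed have total size $o(h)$ in probability, so the convergences of Proposition~\ref{prop:config} still hold in probability, and the degree bound persists. If a configuration has $k$ such edges, its probability is multiplied by at most $K^k$.

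We deduce that there are sets $\Omega_S$ of configurations, of total weight at least $\Theta_Se^{-o(h)}$, with the following properties. For $\omega\in\Omega_S$, the graph $G(\omega)$ is simple and $\sum_z\deg(z)^2\le Kh$. The three convergences of Proposition~\ref{prop:config} hold uniformly over $\Omega_S$.

\emph{Step 2: the map $\omega\mapsto G(\omega)$ is $e^{o(h)}$-to-one on $\Omega_S$.} Take any sequence of pairs $\omega,\omega'\in\Omega_S$ with the same labelled graph $G$, and root $G$ at a uniform vertex. A ball carries finitely many possible frames, so the doubly framed graphs are tight. In any subsequential limit, each of the two frames makes the graph distributed as the framed graph $\mathbb G_{x,y}$. By item 3 of Lemma~\ref{lem:core}, the two frames are almost surely equal. Hence, for each $r$, the framed balls of radius $r$ in $\omega$ and $\omega'$ agree around all but $o(h)$ vertices.

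By H\"older's inequality and the degree bound, every set of $o(h)$ vertices satisfies
\begin{equation}\label{eq:holder}
\sum\deg(z)\log(\deg(z)+2)=o(h).
\end{equation}
Also, at most $n/r$ edge gadgets have $r$ or more labelled vertices. So the data (a) and (b) of $\omega$ and $\omega'$ differ at $o(h)$ vertices, and all but $o(h)$ core edges of $\omega'$ are core edges of $\omega$ with the same bit (c). These bounds are uniform, because the sequence of pairs was arbitrary.

Given $\omega$, we describe $\omega'$ as follows. We list the exceptional vertices and give their new data, with at most $(d+2)^d$ choices at a vertex of degree $d$. This determines the core edges of $\omega'$. We then list the exceptional core edges and their bits, and finally choose the root. By \eqref{eq:holder}, there are $e^{o(h)}$ possibilities in total.

\emph{Step 3: adjusting $n$ and $m$.} By Steps 1 and 2, the graphs $G(\omega)$ with $\omega\in\Omega_S$ have total weight at least $\Theta_Se^{-o(h)}$. Their numbers of vertices and edges take $O(h^2)$ values. So the proposition holds for some $(n',m')$ with $(n'/h,m'/h)\to(a,b)$.

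Apply this conclusion to $(a-\varepsilon,b-2\varepsilon)$ instead of $(a,b)$. Then $k=n-n'\sim\varepsilon h$ and $m-m'\sim2k$. Take a connected spanning subgraph of the cube of a path, with $k$ vertices and $m-m'-1$ edges. Attach it by a bridge and distribute the labels. Each resulting graph lies in $\cG(n,m,S)$ and is obtained at most $2m$ times. This gives at least
\[
n!\,h!\,\varkappa(S)^h\exp\big(h\Psi(a-\varepsilon,b-2\varepsilon)-K\varepsilon h-o(h)\big)
\]
connected graphs. We conclude by the continuity of $\Psi$.
\end{proof}

\subsection{$\mathbb G_{x,y}$ is the limit of $G_n$}

\begin{proof}[Proof of Theorems~\ref{thm:local} and~\ref{thm:count}]
In model (P), take $(a,b)=(1/\theta,\mu/\theta)\in\mathcal R$. The pair $(x,y)$ of the introduction is the minimizer of Lemma~\ref{lem:param}.

In model (F), let $x$ be the minimizer on the line $y=1$, with $a=1/\theta$. Then $a=-x\,\partial_x\log\Lambda(x,1)$. Put $b=-\partial_y\log\Lambda(x,1)$. By Proposition~\ref{prop:config}, $(a,b)\in\mathcal R$. The point $(x,1)$ is critical for the convex function $J$, so it is the minimizer associated with $(a,b)$.

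In each model, all graphs of $\cG_n$ have the same weight. By Propositions~\ref{prop:upper} and~\ref{prop:lower}, the total weight of $\cG_n$ is $\Theta_{S_n}e^{o(n)}$, and so is that of its connected graphs. This is Theorem~\ref{thm:count}. By Proposition~\ref{prop:upper}, the graphs whose empirical law or edge density is atypical have weight at most $\Theta_{S_n}e^{-cn}$. Dividing the two estimates gives Theorem~\ref{thm:local}.
\end{proof}

\end{document}
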